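\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dvol}{\mathrm{dvol}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\title{$G_2$-instantons with prescribed bubbling locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove converses to Tian's bubbling theorem for a fixed torsion-free $G_2$-structure, without symmetry assumptions. On a compact domain satisfying a mild topological condition, every immersed associative without closed components is a bubbling locus of $SU(2)$ instantons, and so is every limit of such associatives. On asymptotically conical $G_2$-manifolds we construct global instantons from unobstructed associatives carrying a suitable harmonic spinor. We obtain a smooth instanton on $\R^7$ whose tangent cone at infinity is the Harvey--Lawson cone, superpositions of arbitrary anti-self-dual connections along skew planes, and instantons on the Bryant--Salamon $\R^4\times S^3$ with decaying curvature, no continuous symmetry and arbitrarily many parameters.
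\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the ways in which $G_2$-instantons can degenerate. The energy lost by a sequence of $G_2$-instantons is carried by an associative cycle, which may in principle be very singular, and any attempt to count instantons has to take account of the cycles that really occur. Few are known to do so. We show that on a domain with boundary essentially all smooth associatives occur, together with many singular ones. We also produce complete solutions which serve as local models for this behaviour.

\subsection{$G_2$-instantons and bubbling}

Let $(X^7,\varphi)$ be a $G_2$-manifold, so that $\varphi$ is torsion-free, and put $\psi=*\varphi$. A connection $A$ with compact gauge group is a \emph{$G_2$-instanton} if $F_A\wedge\psi=0$. A $3$-dimensional submanifold or current is \emph{associative} if it is calibrated by $\varphi$. Donaldson--Thomas \cite{DT} proposed to extract invariants of $X$ from $G_2$-instantons. Tian \cite{Tian} showed that a sequence with bounded energy subconverges away from a closed set, and that the energy which is lost concentrates on a rectifiable associative current.

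We normalise the basic $SU(2)$ instanton on $\R^4$ to have energy $8\pi^2$. Write $\|T\|$ for the volume measure, with multiplicity, of an associative $T$. We say that a sequence $A_n$ of smooth $SU(2)$ $G_2$-instantons \emph{bubbles along $T$}, and that $T$ is a \emph{bubbling locus}, if
\begin{equation}\label{eq:bubble}
|F_{A_n}|^2\dvol\longrightarrow 8\pi^2\|T\|
\end{equation}
as Radon measures. By $\epsilon$-regularity \cite{Nak}, the curvature then tends to zero locally uniformly away from $T$.

Donaldson--Segal \cite{DS} and Haydys \cite{Hay} explained that bubbling along a smooth associative should be governed by a Fueter section. In the simplest case this is a nowhere vanishing harmonic spinor. Walpuski \cite{Wal} proved a corresponding gluing theorem on closed $G_2$-manifolds, under unobstructedness hypotheses and with the $G_2$-structure varying along with the instanton; see also Brendle's work \cite{Bre} in dimension $8$. For a fixed holonomy $G_2$ metric, Lotay--Oliveira \cite{LO} showed that the energy of Clarke's instantons \cite{Cla} concentrates on the associative $S^3$ in the Bryant--Salamon (BS) manifold $\R^4\times S^3$. Their method, like that of later work such as \cite{ST}, uses symmetry to reduce the equations to ODEs. Further examples come from Hermitian--Yang--Mills connections, but there the locus is the product of a line or circle with a complex curve. We know of no earlier example in which a bubbling locus has an isolated singular point.

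\subsection{Summary}

Our first main result requires no nondegeneracy assumption.

\begin{theorem}\label{thm:domain}
Let $\Omega$ be a compact connected domain with smooth nonempty boundary in a $G_2$-manifold, with $H^1(\Omega,\partial\Omega;\R)=0$. Let $P$ be an associative which is properly immersed in a neighbourhood of $\Omega$ and has no compact component. Then $P$ is a bubbling locus in the interior of $\Omega$.
\end{theorem}

\noindent Multiplicities are allowed, since one may immerse several copies of a component. It follows that a closed connected associative in a closed manifold with holonomy $G_2$ is always a bubbling locus outside an arbitrarily small ball. It also follows that bubbling loci can have singularities containing cones over surfaces of arbitrarily high genus. See Corollary \ref{cor:domain}.

To obtain instantons on complete manifolds we work in the asymptotically conical (AC) setting, with radius function $r\geq1$. An associative $P$ with a spin structure has a Dirac operator on its spinor bundle $S$. It has another on its normal bundle $N$, which governs its deformations \cite{McL}. We write $D$ for either of them and for their sum.

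\begin{theorem}\label{thm:AC}
Let $P$ be an AC associative in an AC $G_2$-manifold $X$, and let $\nu\in[0,1)$. Suppose that:
\begin{itemize}
\item[(i)] $P$ has a nowhere vanishing harmonic spinor $\Psi$ with $|\Psi|$ comparable to $r^\nu$;
\item[(ii)] for some $\lambda>-\frac32(1+\nu)$, every solution of $Dv=0$ on $S\oplus N$ with $|v|=O(r^\lambda)$ is zero.
\end{itemize}
Then for all small $\epsilon>0$ there is a smooth $G_2$-instanton $A_\epsilon$ on $X$, with holonomy $SU(2)$, such that the following hold.
\begin{itemize}
\item[(a)] As $\epsilon\to0$, $A_\epsilon$ bubbles along $P$. Transversely to $P$ at $x$ it is modelled on the basic instanton of scale $\epsilon|\Psi(x)|$.
\item[(b)] For large $R$, $\sup_{r=R}|F_{A_\epsilon}|$ is comparable to $\epsilon^{-2}R^{-2\nu}$.
\item[(c)] For fixed $\epsilon$, the tangent cone at infinity of $A_\epsilon$ is the asymptotic cone $C$ of $P$. That is, the blow-downs of $A_\epsilon$ converge to the trivial connection away from $C$, and their energy measures converge to $8\pi^2\|C\|$.
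\end{itemize}
\end{theorem}

\noindent On $\R^7$ the construction gives the following.

\begin{theorem}\label{thm:flat}
\begin{itemize}
\item[(a)] There is a smooth $G_2$-instanton on $\R^7$ with holonomy $SU(2)$ and decaying curvature whose tangent cone at infinity is the Harvey--Lawson cone over $T^2$.
\item[(b)] Let $P_1,\dots,P_k\subset\R^7$ be disjoint affine associative planes, no two of which contain parallel lines. Let $B_j$ be a finite energy anti-self-dual (ASD) connection on the normal space of $P_j$, with a compact connected gauge group independent of $j$. For small $\epsilon>0$ there is a smooth $G_2$-instanton on $\R^7$ which converges, as one goes to infinity along $P_j$, to $B_j$ rescaled by $\epsilon$. Its tangent cone at infinity is the union of the corresponding linear planes, weighted by the energies of the $B_j$.
\end{itemize}
\end{theorem}

\noindent Part (b) is a $G_2$ counterpart of the ``instantons at angles'' in dimension $4k$ of Papadopoulos--Teschendorff \cite{PT}. The closest precedent for (a) is Y.~Li's singular Hermitian--Yang--Mills connection on $\mathbb{C}^3$, whose curvature concentrates along a line at infinity \cite{Li}. For the Ginzburg--Landau equations, entire solutions concentrating on minimal submanifolds were found by Badran--del Pino \cite{BdP}.

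On the BS manifold, the symmetric $SU(2)$ instantons of \cite{Cla,LO,ST} come in one-parameter families. Without symmetry there are many more.

\begin{theorem}\label{thm:BS}
For each $k\geq1$ the BS $\R^4\times S^3$ carries $G_2$-instantons with holonomy $SU(2)$ and $|F|=O(r^{-1})$ whose tangent cone at infinity is a union of $k$ cones over tori. The tangent cones obtained depend on $6k$ parameters. For $k\geq2$ and generic parameters, these instantons are not preserved by any one-parameter subgroup of the symmetry group $SU(2)^3$.
\end{theorem}

\noindent The article is organised as follows. In \S\ref{sec:approx} we write down explicit approximate solutions, and in \S\ref{sec:linear} we study the linearised equation. The general strategy, of grafting in a family of ASD connections and separating their fibrewise deformations from the remaining directions, is that of \cite{Bre,Wal}. The main new point is Proposition \ref{prop:parametrix}, a parametrix whose error gains a power of the ratio between the size of the instanton and the local scale of the geometry. It lets us treat the limits $\epsilon\to0$ and $r\to\infty$ at once, and it is compatible with a boundary. We prove Theorems \ref{thm:AC}--\ref{thm:BS} in \S\ref{sec:AC} and Theorem \ref{thm:domain} in \S\ref{sec:domain}. Appendix \ref{app} contains the facts we need about Dirac operators on $3$-manifolds.

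We do not obtain instantons on closed $G_2$-manifolds, and in all our sequences the limit away from the bubbling locus is flat.

\section{The approximate solutions}\label{sec:approx}

In \S\ref{ss:eq} we put the instanton equation in elliptic form, and in \S\ref{ss:tube} we describe a neighbourhood of an associative. We record the properties of the basic instanton in \S\ref{ss:basic} and graft it along the associative in \S\ref{ss:graft}.

\subsection{The equations}\label{ss:eq}

We identify vectors and $1$-forms, and write $\times$ for the cross product. For a $2$-form $F$ put $\cc(F)=\sum_{j<k}F(e_j,e_k)\,e_j\times e_k$, where $(e_j)$ is an orthonormal frame. Up to sign this is $*(F\wedge\psi)$. Hence $A$ is a $G_2$-instanton if and only if $\cc(F_A)=0$, and $d_A^*\cc(F_A)=0$ for every connection $A$.

The spinor bundle of $X$ is $\Sp=\R\oplus TX$, with $u\cdot(\Phi,a)=(-\langle u,a\rangle,\Phi u+u\times a)$. Its Dirac operator, coupled to the adjoint bundle, is
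$$L_A(\Phi,a)=\big(d_A^*a,\ d_A\Phi+\cc(d_Aa)\big).$$
For $\ba=(\Phi,a)$, the system $d_A^*a=0$, $d_{A+a}\Phi+\cc(F_{A+a})=0$ is the elliptic equation
\begin{equation}\label{eq:main}
\mathbf{e}+L_A\ba+Q(\ba,\ba)=0,\qquad \mathbf{e}=(0,\cc(F_A)),
\end{equation}
where $Q$ is the symmetric bilinear map with $Q(\ba,\ba)=(0,[a,\Phi]+\cc(a\wedge a))$.

\begin{lemma}\label{lem:Higgs}
Let $\ba$ be a $C^{1,\alpha}$ solution of \eqref{eq:main} on a complete noncompact manifold, with $\Phi\to0$ at infinity, or on a compact connected domain, with $\Phi=0$ on its nonempty boundary. Then $A+a$ is a $G_2$-instanton, smooth in the interior.
\end{lemma}
\begin{proof}
Smoothness follows from elliptic regularity. Applying $d_{A+a}^*$ to the second equation gives $d_{A+a}^*d_{A+a}\Phi=0$. Thus $|\Phi|^2$ is subharmonic, and it vanishes by the maximum principle.
\end{proof}

\subsection{Associative submanifolds}\label{ss:tube}

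Until \S\ref{sec:domain}, $X$ is AC: it has one end, on which $\varphi$ converges with all derivatives, at a polynomial rate, to a conical $G_2$-structure. This includes $\R^7$. The associative $P$ is properly embedded, possibly disconnected, and AC. This means that outside a compact set it is a normal graph over a cone $C$ with smooth embedded link, the $j$-th derivative of the graphing field being $O(r^{\mu_0-j})$ for some $\mu_0<1$. We fix $\Psi$ as in Theorem \ref{thm:AC}(i).

We write $\lesssim$ and $\approx$ for bounds with constants independent of $\epsilon$ and of the point. The curvature of $X$, the second fundamental form of $P$ and (by interior estimates) the spinor satisfy
$$|\nabla^j\mathrm{Rm}|\lesssim r^{-2-j},\qquad|\nabla^j\mathrm{II}|\lesssim r^{-1-j},\qquad|\nabla^j\Psi|\lesssim r^{\nu-j}.$$
For a small $\kappa>0$, the exponential map embeds the tube $\mathcal{T}=\{(x,y):y\in N_x,\ |y|<4\kappa r(x)\}$ in $X$. We shall use the functions
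\begin{equation}
\rho=\epsilon r^\nu,\qquad\delta=\rho/r,\qquad\ell=(\rho r)^{1/2},\qquad w=\rho+\mathrm{dist}(\cdot,P).
\end{equation}
Note that $\delta\leq\epsilon$, that $\delta\to0$ at infinity, and that $\rho/\ell=\ell/r=\delta^{1/2}$. We have $w\approx\rho+|y|$ on $\mathcal{T}$ and $w\approx r$ elsewhere. An estimate $O(\cdot)$ on a smooth quantity on $X$ will include its derivatives, each of which costs a factor $w^{-1}$. We fix a cutoff function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Inside cutoffs, $r$, $\rho$ and $\ell$ are evaluated at $x$.

The cross product makes $N$ a Clifford module over $P$, compatibly with the normal connection, and $N\times N\subset TP$. We regard $S$ as a quaternionic line bundle, and choose the sign of its Clifford multiplication so that the volume element acts as it does on $N$. The Clifford-linear maps $N\to S$ then form a quaternionic line bundle $W$ with a connection. Locally we can identify $S$, $N$ and $W$ with $\HH$ so that evaluation $N\times W\to S$ is the quaternion product, and an orthonormal frame $e_1,e_2,e_3$ of $P$ acts by left multiplications $I_1,I_2,I_3$ by orthonormal imaginary quaternions.

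Parallel transport along normal geodesics identifies $TX|_{\mathcal{T}}$ with the pull-back of $TP\oplus N$, preserving $\varphi$. Thus $\Sp=U\oplus N$ on $\mathcal{T}$, where $U=\R\oplus TP$. Clifford multiplication by $TP$ preserves the two summands, and multiplication by $N$ exchanges them. Let $(e_i,e_a)$ be the transported frame of $TP\oplus N$, and let $(\hat e_i,\hat e_a)$ be the corresponding horizontal and vertical vector fields on the total space of $N$. The Jacobi equation gives
\begin{equation}\label{eq:frame}
e_a=\hat e_a+O(w^2/r^2),\qquad e_i=\hat e_i+\textstyle\sum_jO(w/r)\,\hat e_j+O(w^2/r^2).
\end{equation}
The Levi-Civita connection differs by $O(w/r^2)$ from the pull-back of its restriction to $P$. That restriction differs from the direct sum connection on $TP\oplus N$ by $\mathrm{II}$, which exchanges $TP$ and $N$. If $\hat\nabla$ denotes the direct sum connection coupled to $A$, we conclude that
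\begin{equation}\label{eq:Lexp}
\begin{split}
L_A={}&\sum_ie_i\cdot\hat\nabla_{\hat e_i}+\sum_ae_a\cdot\hat\nabla_{\hat e_a}+\Theta\\
&+O(w/r)\hat\nabla_{\hat e_i}+O(w^2/r^2)\hat\nabla_{\hat e_a}+O(w/r^2),
\end{split}
\end{equation}
where $\Theta=O(1/r)$ is algebraic and maps $N$ to $U$.

\subsection{The basic instanton}\label{ss:basic}

For a finite energy ASD connection $B$ on a normal space $\R^4$, put $L_4=\sum_ae_a\cdot\nabla^B_a$. Let $K_B$ be the space of decaying $1$-forms in the kernel of $L_4$. It is the tangent space to the framed moduli space, so it has dimension $8$ for the basic instanton. Its elements are $O(|y|^{-3})$; see \cite[\S3]{Wal}.

We use the charge one case of the ADHM construction. Over $\HH^2\setminus\{0\}$, with coordinates $(p,y)$, consider the quaternionic line bundle
$$\mathbb{E}=\{(h_1,h_2)\in\HH^2:ph_1+yh_2=0\}$$
with the connection given by orthogonal projection. In terms of a unit section $(h_1,h_2)$, its curvature is
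\begin{equation}\label{eq:FF}
\FF(Y,Z)=\frac{2\,\mathrm{Im}\big(\overline{\vartheta(Y)}\,\vartheta(Z)\big)}{|p|^2+|y|^2},\qquad\vartheta(\dot p,\dot y)=\dot ph_1+\dot yh_2.
\end{equation}
In particular $\FF(I_iY,I_iZ)=\FF(Y,Z)$. For $p\neq0$, the restriction $B_p$ of the connection to $\{p\}\times\HH$ is the basic instanton of scale $|p|$.

For a constant $Y\in\HH^2$, let $\iota_pY$ be the restriction of $\FF(Y,\cdot)$ to $\{p\}\times\HH$. By homogeneity, and because $h_2=0$ where $p=0$,
\begin{equation}\label{eq:iotabound}
|\nabla^j\FF|\lesssim(|p|+|y|)^{-2-j},\qquad|\nabla^j\iota_pY|\lesssim|Y|\,|p|\,(|p|+|y|)^{-3-j}.
\end{equation}
The next lemma expresses the well-known flatness of the charge one moduli space.

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(a)] The map $\iota_p$ commutes with each $I_i$ and is an isomorphism $\HH^2\to K_{B_p}$.
\item[(b)] There are constants $c_1,c_2>0$ with $\|\iota_p(\dot p,\dot y)\|^2_{L^2}=c_1|\dot p|^2+c_2|\dot y|^2$ for all $p$.
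\item[(c)] For $Y,Y'\in\HH^2$, the restriction of $(\nabla_{Y'}\FF)(Y,\cdot)$ to $\{p\}\times\HH$ is $L^2$-orthogonal to $K_{B_p}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The first claim follows from the invariance of $\FF$. By the Bianchi identity, $d_{B_p}\iota_pY$ is the restriction of $\nabla_Y\FF$. This is invariant under each $I_i$, hence ASD. So $L_4\iota_pY$ has no $TP$-component, for any $Y$. Since $L_4\iota_p(I_1Y)=-e_1\cdot L_4\iota_pY$, it has no $\R$-component either. If $\iota_p(\dot p,\dot y)=0$, then \eqref{eq:FF} gives $\dot y=\dot pp^{-1}y$ for all $y$, so $(\dot p,\dot y)=0$. Both spaces have dimension $8$.

(b) The symmetry $y\mapsto-y$ shows that the two copies of $\HH$ have orthogonal images. On each copy the $L^2$ norm is invariant under the $I_i$, so it is a multiple of the Euclidean norm. The symmetries $(p,y)\mapsto(tpq,ty)$, for $t>0$ and $q\in Sp(1)$, show that the multiples do not depend on $p$.

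(c) Put $T(Y',Y,Z)=\langle(\nabla_{Y'}\FF)(Y,\cdot),\iota_pZ\rangle_{L^2}$. By (b) and translation invariance of the integral in $y$, $T$ is skew in $(Y,Z)$. By the Bianchi identity,
$$T(Y',Y,Z)-T(Y,Y',Z)=\langle d_{B_p}(\FF(Y,Y')),\iota_pZ\rangle_{L^2}.$$
This vanishes on integrating by parts, which \eqref{eq:iotabound} justifies. A tensor which is symmetric in its first two arguments and skew in its last two is zero.
\end{proof}

\subsection{Grafting}\label{ss:graft}

On $\mathcal{T}$ put $p=\epsilon\,\chi(|y|/\kappa r)\,\Psi(x)$, and define
$$E=\{(h_1,h_2)\in\HH\oplus W:ph_1+yh_2=0\}.$$
Let $A$ be the $SU(2)$-connection on $E$ obtained by projection. Where $p=0$ this is the trivial connection on $\HH$, so $(E,A)$ extends to $X$. Away from $P$, the unit section with $h_1>0$ trivialises $E$, and $h_2=-y^{-1}ph_1$. In this trivialisation
\begin{equation}\label{eq:singgauge}
A=O(\rho^2w^{-3})\qquad\text{where }|y|\geq\rho.
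\end{equation}

\begin{proposition}\label{prop:error}
We have $F_A=O(\rho^2w^{-4})$ and $\mathbf{e}=O(\delta^2w^{-2})$.
\end{proposition}
\begin{proof}
The curvature $F_A$ is the sum of $\bar h_2F_Wh_2$ and the form \eqref{eq:FF} evaluated on the covariant derivative of $(p,y)$. Here $h_2=O(\rho/w)$, $\nabla p=O(\delta)$ and $F_W=O(r^{-2})$. So the vertical, mixed and horizontal parts of $F_A$ are
$$O(\rho^2w^{-4}),\qquad O(\rho^2r^{-1}w^{-3}),\qquad O(\delta^2w^{-2})$$
respectively. This proves the first claim, and also the second where $|y|\geq\kappa r$.

Where $|y|\leq\kappa r$, these bounds and \eqref{eq:frame} give
$$\cc(F_A)=\sum_{a<b}F_A(\hat e_a,\hat e_b)\,e_a\times e_b+\sum_{i,a}F_A(\hat e_i,\hat e_a)\,e_i\times e_a+O(\delta^2w^{-2}).$$
The first sum vanishes because $B_p$ is ASD. By Lemma \ref{lem:basic}(a), the second equals $\sum_iI_i\iota_p(\epsilon\nabla_i\Psi,0)=\iota_p(\epsilon D\Psi,0)=0$.
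\end{proof}

\section{The linearised equation}\label{sec:linear}

After introducing norms in \S\ref{ss:norms}, we show in \S\ref{ss:kernel} that $L_A$ reduces to $D$ on the fibrewise deformations of the instanton. We invert two model operators in \S\ref{ss:models}, and combine them in \S\ref{ss:parametrix} to deal with the remaining directions.

\subsection{Weighted norms}\label{ss:norms}

Fix $\alpha\in(0,\frac14)$, to be chosen small later. For a section $f$ of $\Sp\otimes\mathrm{ad}\,E$ and $z\in X$, put
$$|f|_{j,\alpha;z}=\sum_{i\leq j}w(z)^i\sup|\nabla_A^if|+w(z)^{j+\alpha}[\nabla_A^jf]_\alpha,$$
computed on a ball about $z$ whose radius is a small fixed multiple of $w(z)$. By Proposition \ref{prop:error}, the Schauder estimates for $L_A$ hold uniformly in these norms. With $\Lambda_t=\delta^t(\rho/w)^\alpha$, define Banach spaces $\cX_t$ and $\cY_t$ by
$$\|\ba\|_{\cX_t}=\sup_z\frac{w\,|\ba|_{1,\alpha;z}}{\Lambda_t},\qquad\|f\|_{\cY_t}=\sup_z\frac{w^2\,|f|_{0,\alpha;z}}{\Lambda_t}.$$
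For sections of $V=S\oplus N$ over $P$ we define $|\cdot|_{j,\alpha;x}$ in the same way, with $r$ in place of $w$, and set
$$\|g\|_{\cZ_t}=\sup_x\delta^{-t}|g|_{0,\alpha;x},\qquad\|v\|_{\cZ^1_t}=\sup_xr^{-1}\delta^{-t}|v|_{1,\alpha;x}.$$
From now on ``bounded'' means bounded uniformly in $\epsilon$. For $t'>t$, each space with index $t'$ embeds in the one with index $t$, with norm at most $\epsilon^{t'-t}$. The map $Q:\cX_t\times\cX_{t'}\to\cY_{t+t'}$ is bounded.

For a section $v$ of $V$ define the $N$-valued section
$$\iota v=\chi(2|y|/\kappa r)\,\iota_{\epsilon\Psi(x)}v(x).$$
Let $\pi$ be the fibrewise adjoint of $\iota$, so that $\langle\pi f,v\rangle=\int_{N_x}\langle f,\iota v\rangle\,dy$, where $V$ has the metric of Lemma \ref{lem:basic}(b). Note that $\pi$ kills $U$-valued sections.

Since $\int w^{-2}\rho w^{-3}dy\lesssim1$, \eqref{eq:iotabound} shows that for $f\in\cY_t$ the section $\pi f$ is $O(\delta^t)$ in the $C^{0,\alpha}$ norm at scale $\rho$. Passing to scale $r$ costs $\delta^{-\alpha}$. Passing to scale $w$ costs $(w/\rho)^\alpha$, which the decay of $\iota$ absorbs. So we have bounded maps
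\begin{equation}\label{eq:maps}
\iota:\cZ^1_{1+t}\to\cX_t,\qquad\pi:\cY_t\to\cZ_{t-\alpha},\qquad\iota\pi:\cY_t\to\cY_t.
\end{equation}

\subsection{The fibrewise kernel}\label{ss:kernel}

\begin{proposition}\label{prop:kernel}
Let $M=L_A\iota-\iota D$. Then $M:\cZ^1_t\to\cY_t$ and $\pi M:\cZ^1_t\to\cZ_{t+1-2\alpha}$ are bounded.
\end{proposition}
\begin{proof}
Let $\|v\|_{\cZ^1_t}\leq1$; all estimates below are in the norms $|\cdot|_{0,\alpha;z}$. By \eqref{eq:iotabound}, $\iota v=O(r\delta^t\rho w^{-3})$. A horizontal derivative costs $r^{-1}$ and a vertical one costs $w^{-1}$. Hence the second line of \eqref{eq:Lexp} contributes $O(\delta^{t+1}w^{-2})$ to $L_A\iota v$, and so do the derivatives of the cutoff. By Lemma \ref{lem:basic}(a),
$$Mv=\chi(2|y|/\kappa r)\sum_iI_i(\nabla_{Y_i}\FF)(v,\cdot)+\Theta\iota v+O(\delta^{t+1}w^{-2}),$$
where $Y_i=(\epsilon\nabla_i\Psi,0)$.

The last term is bounded in $\cY_{t+1-\alpha}$, as $w\lesssim r$, so \eqref{eq:maps} applies to it. The first two terms are $O(\delta^t\rho w^{-3})$, hence bounded in $\cY_t$. The second is $U$-valued, so $\pi$ kills it. Without the cutoffs, the first would be orthogonal to $K_{B_p}$ by Lemma \ref{lem:basic}(a),(c). Its image under $\pi$ is therefore an integral over $|y|\geq\kappa r/2$, which is $O(\delta^{t+2})$.
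\end{proof}

\subsection{Two model operators}\label{ss:models}

The first model is the product $\R^3\times\R^4$ with the pull-back of a finite energy ASD connection $B$. Here $L_B=D_3+L_4$, where $D_3=\sum_ie_i\cdot\partial_i$. Let $\Pi$ be the fibrewise $L^2$-projection onto $K_B$. Put $\varpi=1+|y|$, and let $C^{j,\alpha}_{-\beta}$ be the space of sections which are $O(\varpi^{-\beta})$ in the $C^{j,\alpha}$ norm at scale $\varpi$.

\begin{lemma}\label{lem:model}
For $\beta=1+\alpha$ there is a bounded linear map $G_B:C^{0,\alpha}_{-\beta-1}\to C^{1,\alpha}_{-\beta}$ with $L_BG_Bf=f-\Pi f$.
\end{lemma}
\begin{proof}
As for $\iota\pi$ in \eqref{eq:maps}, the projection $\Pi$ is bounded on $C^{0,\alpha}_{-\beta-1}$. So we may assume that $\Pi f=0$. Write $f=f_U+f_N$.

On $U$-valued sections $L_B^2=\nabla^*\nabla$, since ASD forms on $\R^4$ lie in $\mathfrak{g}_2$ and act trivially on $U$. The same holds for $L_4^2$ on $\R^4$. There, $L_4$ maps $U$-valued sections of weight $-\beta$ to $N$-valued sections of weight $-\beta-1$. This map is Fredholm, because the flat Dirac operator has no indicial root in $(-3,0)$ \cite{LM}. It is injective by the maximum principle, and by duality its range is the orthogonal complement of $K_B$. Solving on each fibre, we find a continuous $U$-valued $h$ with $L_4h=f_N$ and $|h|\lesssim\varpi^{-\beta}\|f\|$.

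The heat kernel of $\nabla^*\nabla$ on $\R^7$ is the product of the Euclidean one on $\R^3$ and that of $B$ on $\R^4$. The latter is dominated by the Euclidean heat kernel, by Kato's inequality. So the Green's operator $\mathcal{G}$ and its derivative $D_3\mathcal{G}$ have kernels bounded by multiples of $|z-z'|^{-5}$ and $|z-z'|^{-6}$. Put $b=\mathcal{G}f_U-(D_3\mathcal{G})h$. Integrating first over $\R^3$, and using $1<\beta<3$, we get
$$|b|\lesssim\|f\|\int_{\R^4}\left(\frac{\varpi(y')^{-\beta-1}}{|y-y'|^2}+\frac{\varpi(y')^{-\beta}}{|y-y'|^3}\right)dy'\lesssim\varpi^{1-\beta}\|f\|.$$
Now $b$ is $U$-valued and $L_B^2b=f_U-D_3h$ as distributions. Hence $G_Bf=h+L_Bb$ solves $L_BG_Bf=f$. The required bound follows from the interior estimate $\|\ba\|_{C^{1,\alpha}}\lesssim\|L_B\ba\|_{C^{0,\alpha}}+\|\ba\|_{H^{-1}}$, applied on balls of radius comparable to $\varpi$ rescaled to unit size.
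\end{proof}

\noindent The second model is the operator $L_0$ on $X$ for the trivial connection. In the next lemma the H\"older norms are taken with that connection.

\begin{lemma}\label{lem:bulk}
Let $0<t<2$. There is a linear map $G_0$ such that, if $|f|_{0,\alpha;z}\leq\min(1,w/\ell)\Lambda_tw^{-2}$ for all $z$, then $b=G_0f$ solves $L_0b=f$ and
$$|b|_{1,\alpha;z}\lesssim\Lambda_tw^{-1},\qquad|b|_{0,\alpha;z}\lesssim(w/\ell)^{1-\alpha}\Lambda_tw^{-1}.$$
\end{lemma}
\begin{proof}
Write $d=\mathrm{dist}(z,z')$. As $X$ is Ricci-flat with Euclidean volume growth, $L_0^2=\nabla^*\nabla$ has a Green's kernel bounded by a multiple of $d^{-5}$, by Kato's inequality and \cite{LY}. Let $G_0=L_0(\nabla^*\nabla)^{-1}$. Interior estimates bound its kernel by a multiple of $d^{-5}/\min(d,r(z))$. The kernel is symmetric, so we may assume that $r(z)\geq r(z')$. Then $d\lesssim r(z)$, and so $|G_0(z,z')|\lesssim d^{-6}$.

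We claim that if $0<\beta<3$ and $-6<c-\beta<0$, then
\begin{equation}\label{eq:conv}
\int_Xd^{-6}\,r(z')^cw(z')^{-\beta-1}dz'\lesssim r(z)^cw(z)^{-\beta}.
\end{equation}
Consider first the region where $d$ is at most a small multiple of $r(z)$. If $w(z)\approx r(z)$ the bound is clear. Otherwise we integrate along $P$ first, and use
$$\int_{\R^4}|y-y'|^{-3}(\rho+|y'|)^{-\beta-1}dy'\lesssim(\rho+|y|)^{-\beta}.$$
Outside this region, the dyadic shell $r\approx R$ contributes at most a multiple of $(R+r(z))^{-6}R^{c-\beta+6}$. These contributions sum to a multiple of $r(z)^{c-\beta}$, which proves the claim.

We have $|f|\leq\delta^t\rho^\alpha w^{-2-\alpha}$ and $|f|\leq\delta^t\rho^\alpha\ell^{-1}w^{-1-\alpha}$. Apply \eqref{eq:conv} with $\beta=1+\alpha$ and $\beta=\alpha$ respectively. The values of $c-\beta$ are $(t+\alpha)(\nu-1)-1$ and $(t+\alpha)(\nu-1)-\frac12(1+\nu)$, which both lie in $(-6,0)$. We find that $|b|\lesssim\Lambda_tw^{-1}$ and $|b|\lesssim\Lambda_t\ell^{-1}$. The first estimate in the statement now follows from the Schauder estimates, and the second by interpolation.
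\end{proof}

\subsection{The parametrix}\label{ss:parametrix}

\begin{proposition}\label{prop:parametrix}
Let $0<t<2$. For small $\epsilon$ there are bounded linear maps $G:\cY_t\to\cX_t$ and $K:\cY_t\to\cY_{t+\frac12-\alpha}$ such that
$$L_AGf=f-\iota\pi f+Kf.$$
\end{proposition}
\begin{proof}
Let $\|f\|_{\cY_t}\leq1$. We call a term \emph{negligible} if it is bounded in $\cY_{t+\frac12-\alpha}$. We first solve the equation within distance $\ell$ of $P$, and then remove what is left using $G_0$.

\emph{Step 1.} Cover $P$ by balls $\mathcal{B}_j$ with centres $x_j$ and radii comparable to $\ell_j=\ell(x_j)$, such that the doubled balls have bounded overlap. Let $\beta_j$ be a subordinate partition of unity. Let $\zeta_j$ be a cutoff supported in $\mathcal{T}_j=\{x\in2\mathcal{B}_j,\ |y|<4\ell_j\}$ and equal to $1$ on $\{x\in\mathcal{B}_j,\ |y|\leq3\ell_j\}$. We choose these so that their $i$-th derivatives are bounded by multiples of $\ell_j^{-i}$. Put $\zeta=\chi(|y|/\ell)$.

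Normal coordinates at $x_j$ and radially parallel frames identify $\mathcal{T}_j$ with a subset of $\R^3\times\R^4$. On it, $p=\epsilon\Psi(x)$ differs from $p_j=\epsilon\Psi(x_j)$ by $O(\delta^{1/2}\rho)$. We identify $E$ with the bundle carrying $B_{p_j}$ by parallel transport in $\mathbb{E}$ from $(p_j,y)$ to $(p,y)$. By \eqref{eq:Lexp} and \eqref{eq:iotabound},
\begin{equation}\label{eq:freeze}
L_A-L_{B_{p_j}}=O(\delta^{1/2})\nabla+O(\delta^{1/2}w^{-1}),\qquad\iota_p-\iota_{p_j}=O(\delta^{1/2}\rho w^{-3})
\end{equation}
on $\mathcal{T}_j$. Let $G_j$ and $\Pi_j$ be the operators of Lemma \ref{lem:model} for $B_{p_j}$, obtained by rescaling from $|p_j|=1$. Define
$$\ba_j=G_j(\beta_j\zeta f),\qquad\ba'=\sum_j\zeta_j\ba_j.$$
Then $\ba'$ is bounded in $\cX_t$. By \eqref{eq:freeze}, up to negligible terms,
\begin{equation}\label{eq:remainder}
f-\iota\pi f-L_A\ba'=(1-\zeta)f-\sum_jd\zeta_j\cdot\ba_j+\Big(\sum_j\zeta_j\beta_j\Pi_j(\zeta f)-\iota\pi f\Big).
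\end{equation}

The term in brackets is bounded in $\cY_t$. On $|y|\leq\ell$ it is negligible. Indeed, there $\zeta_j\beta_j=\beta_j$, the maps $\iota_p$ and $\iota_{p_j}$ are compared in \eqref{eq:freeze}, and replacing $f$ by $\zeta f$ changes $\pi f$ by at most a multiple of
$$\delta^t\int_{|y|\geq\ell}\rho w^{-5}dy\lesssim\delta^{t+\frac12}.$$
We may therefore multiply the term in brackets by $1-\chi(2|y|/\ell)$, at the cost of a negligible term. Let $f^\flat$ be the right-hand side of \eqref{eq:remainder} after this change. Its first and third terms are supported where $w\gtrsim\ell$, and its second is $O(\ell^{-1}\Lambda_tw^{-1})$ and supported where $w\lesssim\ell$. Hence
\begin{equation}\label{eq:flat}
|f^\flat|_{0,\alpha;z}\lesssim\min(1,w/\ell)\Lambda_tw^{-2}.
\end{equation}

\emph{Step 2.} Put $\xi=1-\chi(|y|/\rho)$, extended by $1$ outside $\mathcal{T}$. In the trivialisation of \eqref{eq:singgauge} we may form $b=G_0(\xi f^\flat)$. By Lemma \ref{lem:bulk}, $\xi b$ is bounded in $\cX_t$, and
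$$L_A(\xi b)-f^\flat=(\xi^2-1)f^\flat+O(\rho^2w^{-3})\,b.$$
The first term on the right is supported where $w\approx\rho$, so it is negligible by \eqref{eq:flat}. The second is bounded by a multiple of
$$(\rho/w)^2(w/\ell)^{1-\alpha}\Lambda_tw^{-2}\leq\delta^{(1-\alpha)/2}\Lambda_tw^{-2},$$
so it is negligible too. We set $Gf=\ba'+\xi b$, which is linear in $f$.
\end{proof}

\section{$G_2$-instantons on AC manifolds}\label{sec:AC}

We solve the nonlinear equation in \S\ref{ss:exist}, which proves Theorem \ref{thm:AC}. We then treat $\R^7$ in \S\ref{ss:flat} and the BS manifold in \S\ref{ss:BS}.

\subsection{Solutions and their properties}\label{ss:exist}

\begin{proposition}\label{prop:solve}
Suppose that, for some $s\in(\frac12,1)$, the operator $D$ has a bounded right inverse $D^{-1}:\cZ_{1+s}\to\cZ^1_{1+s}$, and that $\alpha$ is small in terms of $s$. Then for small $\epsilon$, equation \eqref{eq:main} has a solution $\ba$ which is bounded in $\cX_s$.
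\end{proposition}
\begin{proof}
Choose $\tau\in(s+\frac12,2s)$, so that $1<\tau<1+s$, and apply Proposition \ref{prop:parametrix} with $t=\tau$. For $(f,g)$ in the unit ball of $\cY_\tau\times\cZ_{1+s}$ put
$$v=D^{-1}g,\qquad\ba=Gf+\iota v,\qquad\mathcal{N}(f,g)=\mathbf{e}+Kf+Mv+Q(\ba,\ba).$$
The left-hand side of \eqref{eq:main} is $f+\iota(g-\pi f)+\mathcal{N}$. So it suffices to find a fixed point of the map $(f,g)\mapsto-(\mathcal{N},\pi\mathcal{N})$.

Propositions \ref{prop:error}--\ref{prop:parametrix} and \eqref{eq:maps} give the following bounds on the terms of $\mathcal{N}$.
$$
\begin{array}{l|l|l}
\text{term}&\text{bounded in}&\text{image under $\pi$ bounded in}\\ \hline
\mathbf{e}&\cY_{2-\alpha}&\cZ_{2-2\alpha}\\
Kf&\cY_{\tau+\frac12-\alpha}&\cZ_{\tau+\frac12-2\alpha}\\
Mv&\cY_{1+s}&\cZ_{2+s-2\alpha}\\
Q(Gf,Gf+2\iota v)&\cY_{\tau+s}&\cZ_{\tau+s-\alpha}\\
Q(\iota v,\iota v)&\cY_{2s}&\{0\}
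\end{array}
$$
The last entry holds because $\iota v$ is $N$-valued and $N\times N\subset TP$. For small $\alpha$, every index in the middle column exceeds $\tau$, and every index in the last column exceeds $1+s$. Each term is constant, linear or quadratic in $(f,g)$. Hence, on the unit ball, both the size of our map and its Lipschitz constant are bounded by a multiple of a positive power of $\epsilon$. The contraction mapping theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AC}]
Put $\mu=\nu+s(\nu-1)$. Up to a common factor $\epsilon^{1+s}$ in the norms, $\cZ^1_{1+s}$ and $\cZ_{1+s}$ are the usual weighted H\"older spaces on $P$ of rates $\mu$ and $\mu-1$. By Lockhart--McOwen theory \cite{LM}, $D$ is Fredholm between them for $\mu$ outside a discrete set, and its cokernel is then dual to its kernel at rate $-2-\mu$. As $s\to\frac12$ we have $-2-\mu\to-\frac32(1+\nu)$. By (ii), we can therefore choose $s\in(\frac12,1)$ for which $D$ has a bounded right inverse.

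Let $\ba=(\Phi,a)$ be given by Proposition \ref{prop:solve}. Then $|\Phi|\lesssim\delta^s/\epsilon$ tends to zero at infinity, so $A_\epsilon=A+a$ is a smooth $G_2$-instanton by Lemma \ref{lem:Higgs}. Moreover,
\begin{equation}\label{eq:close}
w|a|+w^2|F_{A_\epsilon}-F_A|\lesssim\delta^s(\rho/w)^\alpha.
\end{equation}
Thus, near $x\in P$ and at scale $\rho$, the connection $A_\epsilon$ is within $O(\delta^s)$ of the pull-back of $B_{\epsilon\Psi(x)}$. In particular its curvature at $x$ spans $\mathfrak{su}(2)$ and has norm comparable to $\rho^{-2}$. Since $|F_{A_\epsilon}|\lesssim\rho^{-2}$ everywhere, we obtain (b) and the claim about holonomy.

By \eqref{eq:close}, the integral of $|F_{A_\epsilon}-F_A|^2$ over a fibre of $\mathcal{T}$ is $O(\delta^{2s})$, and $|F_{A_\epsilon}|^2\lesssim\delta^{2s}r^{-4}$ outside $\mathcal{T}$. By the proof of Proposition \ref{prop:error}, the integral of $|F_A|^2$ over a fibre tends to $8\pi^2$ as $\delta\to0$, and concentrates at scale $\rho$. Finally, \eqref{eq:singgauge} and \eqref{eq:close} show that where $w\approx r$ the connection form of $A_\epsilon$ is $O(\delta^s/r)$. Letting $\epsilon\to0$ gives (a), and letting $r\to\infty$ gives (c), because $\delta\to0$ in both limits. By ellipticity of \eqref{eq:main}, the connections converge with all derivatives.
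\end{proof}

\subsection{Solutions on $\R^7$}\label{ss:flat}

\begin{proof}[Proof of Theorem \ref{thm:flat}(a)]
We use the Harvey--Lawson special Lagrangian \cite{HL}
$$P=\Big\{\big(\sqrt{1+u^2}\,e^{i\theta_2},\ ue^{i(\theta_1-\theta_2/2)},\ ue^{-i(\theta_1+\theta_2/2)}\big):u\geq0\Big\}\subset\mathbb{C}^3\subset\R^7.$$
It is an AC associative solid torus, asymptotic to the Harvey--Lawson cone. The angles are taken modulo $(2\pi,0)$ and $(\pi,2\pi)$, and the metric is
$$dt^2+2u^2d\theta_1^2+\big(1+\tfrac32u^2\big)d\theta_2^2,\qquad dt^2=\Big(2+\frac{u^2}{1+u^2}\Big)du^2.$$
In the notation of Lemma \ref{lem:torus} we have $l_1^2=\frac23$ and $l_2^2=\frac12$. Taking $n=\frac34$ there gives a spinor as in Theorem \ref{thm:AC}(i), with $\nu=\sqrt{3/2}-1\in(0,1)$. The same lemma gives (ii) for $S$, with $\lambda=-\frac54$.

It remains to check (ii) for $N$. If $n_0$ is a unit normal to $\mathbb{C}^3$, the map $(f,\eta)\mapsto fn_0+\eta\times n_0$ identifies $\R\oplus TP$ with $N$. It turns $Dv=0$ into $d^*\eta=0$, $df=\pm*d\eta$. Suppose that $v=O(r^{-5/4})$. Then $f$ is harmonic and decays, so $f=0$ and $\eta$ is closed. The generator of $H_1(P)$ is represented by loops of length $O(R)$ at radius $R$, so $\eta$ has no periods. Hence $\eta=dh$, where $h$ is harmonic and has a limit at infinity. So $\eta=0$, and Theorem \ref{thm:AC} applies.
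\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}(b)]
The union $P$ of the planes is an AC associative. We repeat the construction with $\nu=0$, changing $A$, $V$ and $\iota$ as follows.

By Uhlenbeck's removable singularity theorem \cite{Uhl}, there is a gauge near infinity in $\R^4$ in which $B_j=O(|y|^{-3})$. On the tube about $P_j$, let $A$ be the pull-back of $B_j$ rescaled by $\epsilon$, multiplied in this gauge by $\chi(|y|/\kappa r)$. Elsewhere let $A$ be trivial. Then \eqref{eq:singgauge} holds. So does Proposition \ref{prop:error}, because $\mathbf{e}$ is supported where $w\approx r$.

Over $P_j$, let $V$ be the trivial bundle with fibre $K_{B_j}$ and the $L^2$ metric. It is a Clifford module, because $L_4$ anticommutes with each $e_i$. Put $\iota v=\chi(2|y|/\kappa r)\,\epsilon^{-2}v(x)(y/\epsilon)$, which is $O(|v|\rho w^{-3})$. The bounds \eqref{eq:maps} follow as before. Proposition \ref{prop:kernel} holds because $M$ now consists only of derivatives of the cutoff. Lemma \ref{lem:model} was proved for all $B$, and the differences in \eqref{eq:freeze} are now zero, so Proposition \ref{prop:parametrix} holds as well.

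Finally, $D$ is a sum of copies of the Dirac operator on $\R^3$, which is invertible at all rates in $(-2,0)$. So Proposition \ref{prop:solve} applies with $s=\frac34$. We obtain a $G_2$-instanton satisfying \eqref{eq:close}, and the claims follow because $\delta\to0$ at infinity.
\end{proof}

\begin{remark}
Generic associative planes satisfy the hypothesis of Theorem \ref{thm:flat}(b). Indeed, $G_2\ltimes\R^7$ acts transitively on $\R^7$ and on the sphere at infinity, and $3+3<7$, $2+2<6$.
\end{remark}

\subsection{Solutions on the Bryant--Salamon $\R^4\times S^3$}\label{ss:BS}

We use the description of the BS metric \cite{BS} given in \cite[\S2.2]{LO}. Let $T_i$ be a basis of $\mathfrak{su}(2)$ with $[T_i,T_j]=2\epsilon_{ijk}T_k$. Put $T_i^\pm=(T_i,\pm T_i)$, and let $\eta_i^\pm$ be the dual left-invariant forms on $SU(2)^2$. Away from the singular orbit, the metric is
$$dt^2+4A_1^2\sum_i(\eta_i^+)^2+4B_1^2\sum_i(\eta_i^-)^2,\qquad A_1=\frac r3\sqrt{1-r^{-3}},\quad B_1=\frac r{\sqrt3},$$
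where $dr/dt=\sqrt{1-r^{-3}}$ and $r(0)=1$. One has
\begin{equation}\label{eq:Adot}
\dot A_1=\tfrac12\big(1-A_1^2/B_1^2\big)=\tfrac16(2+r^{-3})\in\big(\tfrac13,\tfrac12\big].
\end{equation}
The form $\varphi$ has constant coefficients in the orthonormal frame $\partial_t$, $E_i^+=T_i^+/2A_1$, $E_i^-=T_i^-/2B_1$, and $\partial_t,E_1^-,E_1^+$ span an associative plane. So the closure $P_*$ of the set of points $(t,\exp(\theta_1T_1^++\theta_2T_1^-))$ is an AC associative $\R^2\times S^1$. Its metric is $dt^2+4A_1^2d\theta_1^2+4B_1^2d\theta_2^2$, with angles taken modulo $(2\pi,0)$ and $(\pi,\pi)$.

\begin{lemma}\label{lem:BS}
The associative $P_*$ satisfies the hypotheses of Theorem \ref{thm:AC} with $\nu=\frac12$.
\end{lemma}
\begin{proof}
In Lemma \ref{lem:torus} we have $l_1=\frac23$ and $l_2=\frac2{\sqrt3}$. Taking $n=\frac32$ gives $(1+\nu)^2=\frac9{16}+\frac{27}{16}=\frac94$. This proves (i), and also (ii) for $S$ with $\lambda=-\frac54$.

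Conjugation by $\exp(\theta T_1^+)$ preserves $\varphi$ and fixes $P_*$ pointwise. It induces a parallel complex structure $E_2^\pm\mapsto E_3^\pm$ on $N$, which commutes with Clifford multiplication. By the Koszul formula, the matrices of the normal connection along $\partial_t$, $E_1^+$ and $E_1^-$, in the complex frame $(E_2^+,E_2^-)$, are
$$0,\qquad i\begin{pmatrix}\frac1{2A_1}&0\\0&\frac1{A_1}-\frac{A_1}{2B_1^2}\end{pmatrix},\qquad\frac{iA_1}{2B_1^2}\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
The trace-free parts give the spin connection. By \eqref{eq:Adot}, the scalar part is $i(1+\dot A_1)d\theta_1$, and $1+\dot A_1$ is never an integer. Sections of $N$ have integer frequency in $\theta_1$ in this frame. So Lemma \ref{lem:torus}(a) gives (ii) for $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BS}]
The group $SU(2)^3$ preserves $\varphi$. It acts transitively on each principal orbit and on the link at infinity, which $P_*$ meets in tori, and on the singular orbit $S^3$, which $P_*$ meets in a circle. Counting dimensions, the elements $g$ for which $gP_*$ meets $P_*$, or for which their links meet, form a set of codimension at least one. Thus, for almost all $(g_1,\dots,g_k)$, the union $P=\bigcup_jg_jP_*$ is disjoint and is an AC associative. By Lemma \ref{lem:BS}, Theorem \ref{thm:AC} applies to $P$ with $\nu=\frac12$. This gives the instantons, their decay and their tangent cones.

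The link of $P_*$ is preserved by a maximal torus $T^3\subset SU(2)^3$. A larger connected subgroup contains a factor $SU(2)$, whose orbits in the link $SU(2)^3/\Delta SU(2)$ are $3$-dimensional, so it cannot preserve a $2$-torus. Hence the tangent cone determines the cosets $g_jT^3$ up to finite ambiguity, which gives $6k$ parameters. A one-parameter group preserving the instanton preserves each component of the link of its tangent cone. It therefore lies in $\bigcap_jg_jT^3g_j^{-1}$, which is generically finite when $k\geq2$.
\end{proof}

\begin{remark}
By a diagonal argument, every finite sum of translates $gP_*$, with any positive integer multiplicities and any intersections, is a bubbling locus of instantons defined on all of $\R^4\times S^3$.
\end{remark}

\section{$G_2$-instantons on compact domains}\label{sec:domain}

On an associative with boundary, the analogues of both hypotheses of Theorem \ref{thm:AC} hold automatically. In return we must impose $\Phi=0$ on the boundary, which we do in \S\ref{ss:bdry}. We prove Theorem \ref{thm:domain} and draw its consequences in \S\ref{ss:loci}.

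\subsection{The boundary condition}\label{ss:bdry}

Let $\Omega$ be as in Theorem \ref{thm:domain}, and suppose for now that $P$ is embedded and transverse to $\partial\Omega$. Put $P_0=P\cap\Omega$. Assume also that $\Omega$ is \emph{adapted} to $P$, meaning that $\Omega\cap\mathcal{T}=\{(x,y)\in\mathcal{T}:x\in P_0\}$. Let $\Psi$ be a nowhere vanishing harmonic spinor near $P_0$.

We take $r\equiv1$, so that $\rho=\delta=\epsilon$, and use H\"older norms up to the boundary. Then \S\ref{sec:approx} and \S\S\ref{ss:norms}--\ref{ss:kernel} apply without change.

\begin{proposition}\label{prop:bdry}
Proposition \ref{prop:parametrix} holds on $\Omega$, with the additional property that the $\R$-component of $Gf$ vanishes on $\partial\Omega$.
\end{proposition}
\begin{proof}
We first adapt Lemma \ref{lem:model} to the half-space $\{x_1\geq0\}\subset\R^3\times\R^4$. Extend $f$ evenly in $x_1$, and let $\Phi$ be the $\R$-component of $G_Bf$ on $\{x_1=0\}$. Define the single layer potential
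$$u(z)=2\int_{\{x_1'=0\}}\mathcal{G}(z,z')\Phi(z')\,dz'.$$
On the half-space it solves $\nabla^*\nabla u=0$, with $-\partial_1u=\Phi$ on the boundary. Also
$$|u|\lesssim\|f\|\int_{\R^4}|y-y'|^{-3}\varpi(y')^{-\beta}dy'\lesssim\varpi^{1-\beta}\|f\|.$$
The Schauder estimates for the Neumann problem then bound $u$ in $C^{2,\alpha}_{1-\beta}$. The section $L_B(ue_1)$ has $\R$-component $-\partial_1u$, and it lies in the kernel of $L_B$ because $ue_1$ is $U$-valued. So $G_Bf-L_B(ue_1)$ satisfies the conclusion of Lemma \ref{lem:model} and the boundary condition.

Next we adapt Lemma \ref{lem:bulk}. The operator $L_0^2$ is the Hodge Laplacian $\Delta$ on functions and $1$-forms. Impose relative boundary conditions: the function, the tangential part of the $1$-form and the divergence of the $1$-form vanish on $\partial\Omega$. This self-adjoint elliptic problem is invertible, since $H^0(\Omega,\partial\Omega;\R)=H^1(\Omega,\partial\Omega;\R)=0$. Its Green's kernel is bounded by a multiple of $d^{-5}$, and the gradient of the kernel by a multiple of $d^{-6}$ \cite{Sol}.

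Put $G_0=L_0\Delta^{-1}$. The $\R$-component of $G_0f$ is a divergence, which vanishes on $\partial\Omega$. For $f$ as in Lemma \ref{lem:bulk}, integrating along $P$ as before gives $|\Delta^{-1}f|\lesssim\Lambda_t$ and $|G_0f|\lesssim\Lambda_t\ell^{-1}$. The two estimates of that lemma follow from the boundary Schauder estimates for $\Delta$ at scale $w$, and interpolation.

In Step 1 of Proposition \ref{prop:parametrix}, choose the cover so that each ball $2\mathcal{B}_j$ either misses $\partial P_0$ or is centred on it. In the second case use boundary normal coordinates. As $\Omega$ is adapted to $P$, these identify $\mathcal{T}_j\cap\Omega$ with part of the half-space, and \eqref{eq:freeze} still holds. The proof now goes through with the modified operators, since multiplication by cutoffs preserves the boundary condition.
\end{proof}

\subsection{Bubbling loci}\label{ss:loci}

Weak convergence of Radon measures is metrisable. A diagonal argument therefore shows that if the $T_n$ are bubbling loci and $\|T_n\|\to\|T\|$, then $T$ is a bubbling locus.

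\begin{proof}[Proof of Theorem \ref{thm:domain}]
We may assume that $P$ meets $\Omega$. Let $P_1\subset P$ be a compact domain containing the preimage of a neighbourhood of $\Omega$. Each component of $P_1$ has nonempty boundary.

We first reduce to the embedded case. By \cite{McL}, the nearby associative immersions of $P_1$ are the zeros of a smooth map $C^{1,\alpha}(N)\to C^{0,\alpha}(N)$ whose derivative at $0$ is $D$. The pairs of distinct points $x,x'\in P_1$ with the same image form a compact set. By Lemma \ref{lem:Runge}(b), there is a finite-dimensional space $J\subset\ker D$ which maps onto $N_x\oplus N_{x'}$ for all these pairs. Lemma \ref{lem:Runge}(a) and the implicit function theorem give associative immersions $i_u$, for small $u\in J$, with tangent space $J$ at $u=0$. By transversality,
$$\{(u,x,x'):x\neq x',\ i_u(x)=i_u(x')\}$$
is, for small $u$, a $C^1$ manifold of dimension $\dim J+6-7$. So $i_u$ is an embedding for almost all small $u$, and it is smooth in the interior by elliptic regularity. By the observation above, it suffices to treat these embeddings.

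Suppose then that $P$ is embedded. We enlarge $\Omega$ by a collar so that its boundary is transverse to $P$. We then move the boundary slightly near $P$ so that, for small $\kappa$, the domain is adapted to $P$. This does not change its topology, and it still contains the original domain.

Choose a spin structure on $P$. By Lemma \ref{lem:Runge}(b) and compactness, there is a finite-dimensional space of harmonic spinors near $P_0$ which spans every fibre of $S$. As $S$ has real rank $4>3$, almost every member $\Psi$ of this space is nowhere zero. By Lemma \ref{lem:Runge}(a), $D$ has a bounded right inverse on $S\oplus N$. We can therefore apply Proposition \ref{prop:solve} with $s=\frac34$, using the parametrix of Proposition \ref{prop:bdry}. Since $\iota v$ has no $\R$-component, the solution has $\Phi=0$ on $\partial\Omega$. It gives a $G_2$-instanton by Lemma \ref{lem:Higgs}, and \eqref{eq:close} implies \eqref{eq:bubble} as $\epsilon\to0$, exactly as in the proof of Theorem \ref{thm:AC}.
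\end{proof}

\begin{corollary}\label{cor:domain}
\begin{itemize}
\item[(a)] Let $X$ be a closed manifold with holonomy $G_2$, and $P\subset X$ a closed connected associative submanifold. Then $P$ is a bubbling locus in the complement of any sufficiently small closed ball centred on $P$.
\item[(b)] In a ball in any $G_2$-manifold, every current which is a weak limit of associatives as in Theorem \ref{thm:domain} is a bubbling locus.
\item[(c)] For every special Lagrangian cone $C\subset\mathbb{C}^3$ with smooth compact link, $C\cup e^{i\pi/3}C$, counted with multiplicity, is a bubbling locus in the unit ball of $\R^7$.
\end{itemize}
\end{corollary}
\begin{proof}
(a) Let $x$ be the centre of the ball and $\Omega$ the complement of its interior. Then $H^1(\Omega,\partial\Omega;\R)=H^1(X;\R)=0$. Apply Theorem \ref{thm:domain} to $P\setminus\{x\}\subset X\setminus\{x\}$.

(b) For calibrated currents, weak convergence implies convergence of the volume measures.

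(c) Let $\Sigma$ be the link of $C$. For $c>0$, the set
$$\{z\sigma:\sigma\in\Sigma,\ z\in\mathbb{C},\ \mathrm{Im}\,z^3=c,\ 0<\arg z<\pi/3\}$$
is a properly immersed special Lagrangian $\R\times\Sigma$ asymptotic to $C\cup e^{i\pi/3}C$ \cite{Has,Joy}. Let $c\to0$ and use (b).
\end{proof}

\noindent By the work of Haskins--Kapouleas \cite{HK}, the link in (c) can have any odd genus.

These results leave several questions open. We do not know whether every associative integral cycle in a ball is a bubbling locus; by (b), a counterexample could not be a limit of smooth associatives. The Lawlor neck is covered by Theorem \ref{thm:domain} but not by Theorem \ref{thm:AC}, since its planar ends force $\nu=0$ and its dilation field is $O(r^{-2})$. It would also be interesting to follow the instantons of Theorem \ref{thm:flat}(a) as $\epsilon$ grows, and to find out whether the families coming from the three smoothings of the Harvey--Lawson cone are connected to one another.

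\appendix

\section{Dirac operators on $3$-manifolds}\label{app}

Here we prove the two lemmas which were used to check the hypotheses on $D$.

\subsection{Solid tori}

Consider a smooth metric on $\R^2\times S^1$ of the form
$$dt^2+R_1(t)^2d\theta_1^2+R_2(t)^2d\theta_2^2,\qquad t>0,\quad(\theta_1,\theta_2)\in\R^2/\Gamma.$$
We assume that the circle generated by the primitive vector $(2\pi,0)\in\Gamma$ collapses at $t=0$, and that $R_j=l_jt+O(1)$ at infinity, with $l_j>0$. Let $e_0,e_1,e_2$ be the unit coordinate vectors. Consider the Dirac operator twisted by a connection $iq(t)d\theta_1$, in a frame in which Clifford multiplication is constant. A section $(R_1R_2)^{-1/2}f(t)e^{i(m\theta_1+n\theta_2)}$, with $f(t)\in\mathbb{C}^2$, lies in its kernel if and only if
\begin{equation}\label{eq:ODE}
\dot f=\Big(\frac{m+q}{R_1}\sigma_1+\frac n{R_2}\sigma_2\Big)f.
\end{equation}
Here $\sigma_j=ie_0e_j$, for $j=1,2$, are anticommuting Hermitian involutions. For the spinor bundle of the solid torus, $q=0$ and $m\in\frac12+\mathbb{Z}$.

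\begin{lemma}\label{lem:torus}
\begin{itemize}
\item[(a)] Suppose that $m+q$ has no zero, for each frequency $m$ that occurs. Then every bounded element of the kernel which is $o(t^{-1})$ at infinity vanishes. In particular, this holds for harmonic spinors.
\item[(b)] Suppose that $e^{i(\theta_1/2+n\theta_2)}=\pm1$ on $\Gamma$. Then, for some spin structure, there is a nowhere vanishing harmonic spinor $\Psi$ with $|\Psi|\approx t^\nu$ at infinity, where
$$1+\nu=\Big(\frac1{4l_1^2}+\frac{n^2}{l_2^2}\Big)^{1/2}.$$
\end{itemize}
\end{lemma}
\begin{proof}
(a) For each Fourier mode, $f$ tends to zero as $t\to0$ and as $t\to\infty$. By \eqref{eq:ODE},
$$\frac d{dt}\langle\sigma_1f,f\rangle=\frac{2(m+q)}{R_1}|f|^2.$$
The right-hand side has a fixed sign, so $f=0$.

(b) The given signs define a spin structure on $\{t>0\}$. It extends over the core circle, because the sign of $(2\pi,0)$ is $-1$. Take $m=\frac12$ and $q=0$. As $R_1=t+O(t^3)$ near $0$, equation \eqref{eq:ODE} has a solution $f=t^{1/2}(f_0+O(t))$ with $f_0\neq0$. The corresponding spinor $\Psi$ is bounded, so it is weakly harmonic across the core, and hence smooth. It is nonzero on the core because $f_0\neq0$, and nonzero elsewhere by uniqueness for ODEs.

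At infinity, \eqref{eq:ODE} reads $t\dot f=(H+O(t^{-1}))f$, where $H$ has eigenvalues $\pm(1+\nu)$. By Levinson's theorem, $|f|\approx t^{1+\nu}$ or $|f|\approx t^{-1-\nu}$. Part (a) excludes the second case.
\end{proof}

\subsection{Manifolds with boundary}

The following is a standard consequence of unique continuation, in the spirit of the Lax--Malgrange approximation theorem.

\begin{lemma}\label{lem:Runge}
Let $P_0$ be a compact domain in an associative $P$, each of whose components has nonempty boundary. Let $D$ act on $S$ or on $N$.
\begin{itemize}
\item[(a)] The map $D:C^{1,\alpha}(P_0)\to C^{0,\alpha}(P_0)$ has a bounded right inverse.
\item[(b)] Solutions of $Dv=0$ near $P_0$ take arbitrary values at any two distinct points $x,x'\in P_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $Y$ be the double of a slightly larger domain $P_1$. We extend the metric, the spin structure and the bundle $W$ to $Y$, and so extend $D$ to a Dirac operator on $Y$. The open set $\mathcal{O}=Y\setminus P_1$ meets every component of $Y$. By unique continuation, no nonzero element of $\ker D$ vanishes on $\mathcal{O}$. So a finite-dimensional space of smooth sections supported in $\mathcal{O}$ is a complement to the range of $D$. Extending from $P_0$ to $Y$, solving modulo this space and restricting back proves (a).

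For (b), suppose that a functional $\omega=\xi\delta_x+\xi'\delta_{x'}$ annihilates every smooth $v$ for which $Dv$ is supported in $\mathcal{O}$. Then $\omega$ annihilates $\ker D$, so $\omega=Du$ for a distribution $u$. This $u$ annihilates every section which is supported in $\mathcal{O}$ and orthogonal to $\ker D$. After subtracting an element of $\ker D$, we may therefore assume that $u=0$ on $\mathcal{O}$. By unique continuation, $u$ is supported in $\{x,x'\}$. If $u$ were nonzero, then $Du$ would have order at least one, by ellipticity. So $u=0$ and $\omega=0$.
\end{proof}

\end{document}
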